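\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{\mbox{\ \rule{.1in}{.1in}}\medskip}
\newcommand{\stm}[2]{\medskip\noindent\textbf{#1} #2\medskip}

\title{Colorful Partitions and Waists via Power Diagrams with Repeated Sites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the following conjecture of Holmsen, Kyn\v{c}l and Valculescu for $d=3$ and $d=4$. If a colored set of $kn$ points in general position in $\R^d$ can be divided into $n$ sets of $k$ points with at least $d$ colors each, then this can be done with pairwise disjoint convex hulls. The case $k=d$ is a conjecture of Kano and Suzuki. The same method shows that Gromov's theorem on the neighborhoods of fibers of maps $\Sp^d\to\R^m$ remains true, with the same bound, when $\R^m$ is replaced by any metric space of covering dimension $m<d$.
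\end{abstract}

\section{Introduction}

Repeated use of the ham sandwich theorem gives one of the basic results on colored point sets. Here a set in $\R^d$ is in general position if any $d+1$ or fewer of its points are affinely independent.

\stm{Theorem A (Akiyama and Alon, 1989 \cite{AA}).}{Given $dn$ points in general position in $\R^d$, with $n$ points of each of $d$ colors, there are $n$ pairwise disjoint simplices with one vertex of each color.}

Kano and Suzuki conjectured that any number of colors may be allowed, provided that none is used more than $n$ times; each simplex should then have $d$ vertices of different colors (see \cite{KK}). The case of one extra color is known.

\stm{Theorem B (Kano and Kyn\v{c}l, 2018 \cite{KK}).}{Given $dn$ points in general position in $\R^d$ with $d+1$ colors, none used more than $n$ times, there is a partition into $n$ sets of $d$ differently colored points with pairwise disjoint convex hulls.}

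Call a set in $\R^d$ \emph{colorful} if it has at least $d$ colors. Holmsen, Kyn\v{c}l and Valculescu \cite{HKV} made the more general conjecture that Theorem 1 below holds for every $d\ge2$, and proved it in the plane. Blagojevi\'c, Rote, Steinmeyer and Ziegler \cite{BRSZ} proved it when there are exactly $d$ colors, and a continuous relaxation appears in \cite{BPSZ}. Both conjectures remained open already in $\R^3$. We settle the first two open dimensions.

\stm{Theorem 1.}{Let $2\le d\le4$ and $k\ge d$, and let $X$ be a colored set of $kn$ points in general position in $\R^d$. If $X$ has a partition into $n$ colorful sets of $k$ points, then it has such a partition with pairwise disjoint convex hulls.}

Our second result is also proved with convex partitions. Let $\sigma$ be the uniform probability measure on $\Sp^d$, and let $A+t$ be the closed geodesic $t$-neighborhood of $A\subset\Sp^d$.

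\stm{Theorem C (Gromov, 2003 \cite{Gro}; see also \cite{Mem}).}{Every continuous map $f:\Sp^d\to\R^m$, $m\le d$, has a fiber with $\sigma(f^{-1}(y)+t)\ge\sigma(\Sp^{d-m}+t)$ for all $t>0$.}

Karasev and Volovikov \cite{KV} extended this to maps into $m$-manifolds, $m<d$. Their proof uses the Thom class of a diagonal, which is not available for polyhedra. For polyhedral targets the published bounds we know concern only the volume of a fiber, and fall short of the volume of the equator \cite{AKV,AHK}. We show that the estimate for all neighborhoods depends only on the dimension of the target.

\stm{Theorem 2.}{Let $1\le m<d$, let $Y$ be a metric space of covering dimension at most $m$, and let $f:\Sp^d\to Y$ be continuous. There is a point $y\in Y$ such that $\sigma(f^{-1}(y)+t)\ge\sigma(\Sp^{d-m}+t)$ for all $t>0$.}

Both proofs rest on an idea of Sober\'on \cite{Sob}. To equipartition $d$ measures in $\R^d$ (a result found independently by Karasev \cite{Kar}), he used power diagrams whose sites are allowed to coincide. The diagrams are then parametrized by a sphere, Dold's theorem gives a nontrivial partition, and induction finishes the work. We need the following form of Dold's theorem.

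\stm{Theorem D (Dold, 1983 \cite{Dold}; Volovikov, 2000 \cite{Vol}).}{Let $p$ be prime, $G=(\Z_p)^a$, and let $E,F$ be finite $G$-complexes such that no point of $F$ is fixed by all of $G$. If $E$ is $N$-connected and $H^i(F;\Z_p)=0$ for all $i>N$, then there is no equivariant map $E\to F$.}

Indeed, by the localization theorem, one of the differentials $d_2,\dots,d_{N+1}$ in the Borel spectral sequence of $F$ hits the bottom row, while none does for $E$.

With $p$ sites, allowing coincidences raises the equivariant index of the parameter space by about $p$. We spend this gain on test spaces that are not manifolds. Making $p$ points of $\R^m$ equal takes $m(p-1)$ conditions, whereas in an $m$-dimensional complex it takes about $mp$. For large $p$ the gain covers the difference. In Theorem 1 the complex records the overrepresented colors of a cell. In Theorem 2 it approximates $Y$.

\section{Power Diagrams}

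Let $\ell=(\ell_1,\dots,\ell_q)$ be affine functions on a Euclidean space, with sum zero and not all zero. The $j$th \emph{cell} of $\ell$ is the set where $\ell_j=\max_i\ell_i$. The cells form a power diagram. Equal functions share a cell, and cells of different functions have disjoint interiors. If the functions are linear, the cells are cones.

Fix $k\ge d$. A set $X$ of $kn$ points with color classes $X_1,X_2,\dots$ is \emph{balanced} if
\[
\sum_i\min(|X_i|,n)\ge dn .
\]
A disjoint union of balanced sets is balanced, and for $n=1$ balanced means colorful. In particular the set in Theorem 1 is balanced. We say that $X$ \emph{splits} if it is the union of at least two nonempty balanced sets with pairwise disjoint convex hulls.

A \emph{$q$-division} of $X$ consists of a tuple $\ell$ and numbers $x_{vj}\ge0$, for $v\in X$ and $1\le j\le q$, such that $\sum_jx_{vj}=1$ and $x_{vj}=0$ unless $v$ is in the $j$th cell. For $A\subset X$ write $\mu_j(A)=\sum_{v\in A}x_{vj}$. As in \cite{BRSZ}, divisions can be rounded with network flows.

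\begin{claim}\label{round}
Let $n=qr$, and let $X$ be a colored set of $kn$ points in general position in $\R^d$. If $X$ has a $q$-division with $\mu_j(X)=kr$ and $\sum_i\min(\mu_j(X_i),r)\ge dr$ for every $j$, then $X$ splits.
\end{claim}

\pf Form a network in which each $v\in X_i$ supplies one unit and is joined to a node $(i,j)$ whenever $v$ lies in the $j$th cell. Join $(i,j)$ to a sink $j'$ by an arc of capacity $r$, and to a sink $j''$ by an unbounded arc. The sinks $j'$ and $j''$ demand $dr$ and $(k-d)r$ units. The division gives a feasible flow, so there is an integral one. It partitions $X$ into $q$ balanced sets of $kr$ points, the $j$th of which lies in the $j$th cell.

Unite the sets that belong to equal functions. At least two sets remain. Any two of them lie on opposite closed sides of a hyperplane $\{\ell_i=\ell_j\}$. The points of $X$ on this hyperplane are affinely independent, so the two convex hulls are disjoint.\eop

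For Theorem 2 we also need to limit the number of repeated functions. Let $p$ be an odd prime, and let $U$ be the space of tuples $(\ell_j)_{j\in\Z_p}$ of linear functions on $\R^{m+2}$ with sum zero. The group $\Z_p$ acts by $(a\ell)_{j+a}=\ell_j$, and the action is free on the unit sphere $S(U)$. Part (b) below uses the partition lattice, in the spirit of \cite{BLZ}.

\begin{claim}\label{tests}
Let $V$ be a real representation of $\Z_p$ of dimension $D$.
\begin{itemize}
\item[(a)] If $P\subset\R^M$ is a finite simplicial complex of dimension at most $m$ and $D\ge mp+1$, there is a continuous equivariant map $\varphi:(\R^M)^p\to V$ whose zeros in $P^p$ are exactly the points of the diagonal.
\item[(b)] If $1\le D\le p-2$, there is a continuous equivariant map $\Psi:S(U)\to V$ such that $\Psi(\ell)=0$ only if $\ell$ has at least $D+2$ different entries.
\end{itemize}
\end{claim}

\pf Let $\Z_p$ act on a finite poset $Q$ whose chains have at most $D$ elements. Send the fixed elements to $0$, send one element of each free orbit to a generic vector, and extend equivariantly to $\xi:Q\to V$. The elements of a chain lie in different orbits, so its non-fixed elements have linearly independent images.

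For (a), let $Q$ be the $p$th power of the poset of nonempty faces of $P$. Its chains have at most $mp+1$ elements. Its order complex triangulates $P^p$ equivariantly, and the fixed elements span the diagonal. Extend $\xi$ linearly to $P^p$. Then extend it to $(\R^M)^p$ by Tietze's theorem and average over the group.

For (b), let $Q$ consist of the partitions of $\Z_p$ with at least $2$ and at most $D+1$ blocks. None is fixed. Put $\xi=0$ on all other partitions. Let $\Pi_t(\ell)$ be the partition into components of the graph that joins $i$ and $j$ when $|\ell_i-\ell_j|\le t$, and set
\[
\Psi(\ell)=\int_0^2\xi(\Pi_t(\ell))\,dt .
\]
This map is equivariant, and it is continuous by dominated convergence. The partitions $\Pi_t(\ell)$ form a chain. If $\ell$ has at most $D+1$ different entries, then $\Pi_t(\ell)\in Q$ for all small $t$, so $\Psi(\ell)\ne0$.\eop

\section{Main proofs}

\subsection{Colorful partitions}

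Let $n=qr$, where $q$ is a power of a prime $p$. Consider a partition of a finite set $X\subset\R^d$ into nonempty sets $B_1,\dots,B_b,A_1,\dots,A_t$, and put $A=\bigcup_iA_i$ and $s=d-b$. Assume that $s\ge1$, $|A_i|\le n$ and $|A|\ge sn$. Let $c_i=\lceil|A_i|/r\rceil-1$. Define $Z$ as the simplicial complex whose faces are the sets of positions in a $q\times t$ array with at most $s-1$ positions in each row and at most $c_i$ positions in column $i$.

\begin{lemma}\label{division}
If $\widetilde H^i(Z;\Z_p)=0$ for all $i\ge s(q-1)-1$, then $X$ has a $q$-division such that, for all $i,j$,
\[
\mu_j(B_i)=|B_i|/q,\qquad \mu_j(A)=|A|/q,\qquad \sum_h\min(\mu_j(A_h),r)\ge sr .
\]
The hypothesis holds in each of the following cases:
\[
\text{(1) } q>s;\qquad \text{(2) } \textstyle\sum_i c_i<s(q-1);\qquad \text{(3) } q=s\text{ and }\sum_i c_i=s(q-1).
\]
\end{lemma}

\pf Index the cells by the elementary abelian group $G$ of order $q$, acting by translations. The tuples $\ell$ of norm one form a sphere $E$ of dimension $(d+1)(q-1)-1$. Fix $\kappa>0$, and for $\ell\in E$ define $\mu_j$ using the weights
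\[
x_{vj}=e^{\kappa\ell_j(v)}\Big/\sum_he^{\kappa\ell_h(v)} .
\]
These are continuous on all of $E$. Put
\[
\delta_j=\Big(sr-\sum_i\min(\mu_j(A_i),r)\Big)_+,\qquad T_{ji}=\delta_j\,(\mu_j(A_i)-r)_+ .
\]
If $\delta_j>0$, then fewer than $s$ of the numbers $\mu_j(A_i)$ exceed $r$. For fixed $i$, at most $c_i$ of them exceed $r$. Thus the support of the nonnegative matrix $T$ is a face of $Z$.

Let $W\subset\R^q$ be the subspace of vectors with sum zero. The deviations $\mu_j(B_i)-|B_i|/q$ and $\mu_j(A)-|A|/q$ form a point of $W^{b+1}$. If this point and $T$ never vanish together, normalizing gives an equivariant map
\[
E\longrightarrow S(W^{b+1})*Z .
\]
The target has no fixed point, because $c_i<q$ and so no face of $Z$ contains a whole column. Its cohomology vanishes in all degrees at least
\[
(b+1)(q-1)+s(q-1)-1=\dim E .
\]
This contradicts Theorem D. Hence for some $\ell$ all the deviations vanish and $T=0$. If $\delta_j$ were positive there, we would have $\mu_j(A_i)\le r$ for all $i$, and then $\sum_i\min(\mu_j(A_i),r)=|A|/q\ge sr$. So every $\delta_j$ is zero. Letting $\kappa\to\infty$ along a subsequence for which $\ell$ and the $x_{vj}$ converge gives the division.

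A face of $Z$ has at most $\min((s-1)q,\sum_ic_i)$ vertices. In cases (1) and (2) this is less than $s(q-1)$. In case (3), a face with $s(q-1)$ vertices fills every row and every column to its limit. It is therefore the only such face containing any one of its facets, and $Z$ has no nonzero cycle of dimension $s(q-1)-1$.\eop

\noindent\textbf{Proof of Theorem 1.}
We show by strong induction on $n$ that every balanced set in general position has the desired partition. This is clear for $n=1$. For $n\ge2$ it is enough to show that $X$ splits.

A set that is colorful after two colors are merged was colorful before. So we may assume that no two colors can be merged with $X$ remaining balanced. Call a color \emph{large} if it has at least $n$ points. If there are at least $d$ large colors, then there are exactly $d$ colors. Apply Lemma \ref{division}(1) with any prime $q\mid n$, taking $d-1$ colors as the $B_i$ and the single points of the last color as the $A_i$. By Claim \ref{round}, $X$ splits.

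Otherwise, let $B_1,\dots,B_b$ be the large colors and $A_1,\dots,A_t$ the others, and let $s=d-b$. Whenever Lemma \ref{division} applies, Claim \ref{round} shows that $X$ splits. Write $a_i=|A_i|\le n-1$ and $\sum_ia_i=sn+e$. Then $e\ge0$ and $t>s$. Since no two colors can be merged,
\begin{equation}\label{merge}
a_i+a_j>n+e\qquad(i\ne j).
\end{equation}
Hence $e\le n-3$. If $b=0$, then $e=(k-d)n$, so $e=0$ and $k=d$.

By case (1) of the lemma we may assume that no prime power greater than $s$ divides $n$. As $n\ge3$, this leaves $s=3$ with $n\in\{3,6\}$, and $s=4$ with $n\in\{3,4,6,12\}$. If $s=4$, then $b=0$, so $k=d=4$ and $e=0$. If also $t=5$, Theorem B gives the partition. We may therefore assume that $t\ge6$ when $s=4$.

\begin{itemize}
\item \emph{$n=3$ or $n=4$.} Here $e=0$. With $q=n$ we get $\sum c_i=sn-t<s(n-1)$, and (2) applies.

\item \emph{$s=3$, $n=6$.} If $t\ge5$, then \eqref{merge} gives $18+e\ge\frac52(7+e)$, so $e=0$. But then the two smallest $a_i$ add up to at least $7$ and the others are at least $4$, so $\sum a_i\ge19$, a contradiction. Thus $t=4$, and the sizes are $(5,5,4,4)$ or $(5,5,5,3+e)$ with $e\le2$.

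For the first, $q=3$ gives $c=(2,2,1,1)$, and (3) applies.

For the second with $e=0$, take $q=2$. Then $c=(1,1,1,0)$ and $Z$ is a proper subcomplex of the boundary of an octahedron. So $H^2(Z;\Z_2)=0$, and the lemma applies.

If $e>0$, then $b=1$, $d=4$ and $|B_1|=6k-18-e\ge10$. Apply the lemma in the same way after moving $e$ points from $A_4$ to $B_1$. Each cell receives mass at least $(|B_1|+e)/2-e\ge3$ from the original $B_1$. So Claim \ref{round} applies to the original coloring.

\item \emph{$s=4$, $n=6$.} The $a_i$ add up to $24$. By \eqref{merge}, $t=6$ and at most one $a_i$ equals $5$. With $q=3$ we get $\sum c_i\le7$, and (2) applies.

\item \emph{$s=4$, $n=12$.} The $a_i$ add up to $48$, the two smallest add up to at least $13$, and the others are at least $7$. If $t\ge7$, the sizes are $(7,7,7,7,7,7,6)$, and (2) applies with $q=3$. Let $t=6$, and let $h$ be the number of sizes that are at least $9$.

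If $h\ge3$, the sizes are $(9,9,9,7,7,7)$, $(9,9,9,8,7,6)$, $(9,9,9,8,8,5)$ or $(10,9,9,7,7,6)$. With $q=4$ we get $\sum c_i\le12$, and (2) or (3) applies.

If $h\le2$, take $q=3$. Then (2) applies unless $c=(2,2,1,1,1,1)$. In that case $\dim Z\le7$, and we must exclude a nonzero $7$-cycle. Every face of such a cycle fills all columns. Deleting a position from the first column leaves only one other way to refill it, and the resulting face must also belong to the cycle. The same is true of the second column. So, keeping the last four columns fixed, we can make the first two columns both meet any prescribed row. Since a row holds at most three positions, the four positions in the last four columns lie in different rows. This is impossible with three rows.\eop
\end{itemize}

\subsection{Waists}

We follow Gromov's plan \cite{Gro,Mem} of cutting the sphere into nearly $m$-dimensional convex pieces whose centers lie in one fiber. His successive bisections are replaced by diagrams with $p$ cells, a few of which may be repeated.

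Let $\mathcal T$ be the set of words of length less than $L$ in the alphabet $\Z_p$. An element $g=(g_v)_{v\in\mathcal T}$ of the iterated wreath product $G$ of $L$ copies of $\Z_p$ acts on words by $g(vj)=g(v)(j+g_v)$. For a $\Z_p$-space $E$, it acts on $E^{\mathcal T}$ by $(gx)_{g(v)}=g_vx_v$. This action is free if the action on $E$ is free. The next lemma is an odd-prime form of Gromov's Borsuk--Ulam lemma; compare \cite{KV,BS}.

\begin{lemma}\label{wreath}
Write $U=T\oplus\mathbb C$ as an orthogonal sum of $\Z_p$-representations, where $\mathbb C$ has real dimension two. Every continuous $G$-equivariant map $S(U)^{\mathcal T}\to T^{\mathcal T}$ has a zero.
\end{lemma}

\pf Let $H=\{(u,z)\in S(U):z\in[0,\infty)\}$. This hemisphere has boundary $S(T)$ and projects homeomorphically onto the unit ball of $T$. The space $\Sigma=(\bigcup_{a\in\Z_p}aH)^{\mathcal T}$ is a free $G$-complex whose top cells form the single orbit of $H^{\mathcal T}$.

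The boundary of $H^{\mathcal T}$ is the sum of the faces obtained by replacing one factor, say the one indexed by $v$, with $S(T)$. The subgroup $\Z_p$ of elements supported at $v$ acts freely on that face and preserves its orientation, since $p$ is odd. Therefore the top cell of $\Sigma/G$ is a cycle modulo $p$.

Equivariant maps $\Sigma\to T^{\mathcal T}$ are sections of an oriented vector bundle over $\Sigma/G$ of rank $\dim\Sigma$. The coordinatewise projection has degree $\pm1$ on $H^{\mathcal T}$ and no zero on its boundary. So the Euler class evaluates to $\pm1$ modulo $p$ on the top cell, and every section has a zero.\eop

From now on $L=\binom{d+1}{m+2}$, and $\pi_1,\dots,\pi_L$ are the coordinate projections $\R^{d+1}\to\R^{m+2}$. A convex cone $C\subset\R^{d+1}$ is \emph{$\delta$-thin} if every $\pi_i(C)$ has solid angle less than $\delta$, the whole space having solid angle $1$. Let $\sigma_C$ be the normalized restriction of $\sigma$ to $C$. Let $\mathcal P$ be the space of probability measures $\nu$ on $\Sp^d$ with barycenter $b(\nu)\ne0$, with the weak topology.

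\begin{lemma}\label{partition}
Let $f$ be as in Theorem 2, let $c:\mathcal P\to\Sp^d$ be continuous, and let $\delta,\varepsilon>0$. There are a point $y\in Y$ and finitely many $\delta$-thin convex cones $C$, with disjoint interiors and total measure at least $1-\varepsilon$, such that $f(c(\sigma_C))=y$ for each of them.
\end{lemma}

\pf Choose a prime $p>2m+6$ with $L(2m+6+1/\delta)<\varepsilon p$. Let $W\subset\R^p$ be the subspace of vectors with sum zero. Then $U\cong W^{m+2}$ is a sum of two-dimensional representations, so we can write
\[
U=T\oplus\mathbb C,\qquad T=W\oplus V_1\oplus V_2,\qquad \dim V_2\in\{mp+1,mp+2\}.
\]
Here $\dim V_1\in\{p-m-4,p-m-5\}$. Take $\Psi:S(U)\to V_1$ from Claim \ref{tests}(b). If $\Psi(\ell)=0$, then $\ell$ has at least $p-m-3$ different entries, so at most $2m+6$ indices carry a repeated function.

Fix $\kappa\ge1$. By passing to the nerve of a fine cover, we obtain a continuous map $\eta$ from $f(\Sp^d)$ to a finite complex $P\subset\R^M$ of dimension at most $m$, whose fibers have diameter less than $1/\kappa$. Take $\varphi:(\R^M)^p\to V_2$ from Claim \ref{tests}(a).

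For $x\in S(U)^{\mathcal T}$ we define a density $\rho_v$ on $\Sp^d$ for each word of length at most $L$. Put $\rho_\emptyset=1$. If $v$ has length $i-1$ and $x_v=\ell$, put
\[
\rho_{vj}(\theta)=\rho_v(\theta)\,\frac{\ell_j(\pi_i\theta)_+^\kappa}{\sum_h\ell_h(\pi_i\theta)_+^\kappa}.
\]
The denominator is positive almost everywhere. So $\sum_j\rho_{vj}=\rho_v$, and each density depends continuously on $x$ in $L^1(\sigma)$. Let $M_v=\int\rho_v\,d\sigma$. Words of length $L$ will be called leaves. The density of a leaf $w$ vanishes outside an open hemisphere, so $\nu_w=\rho_w\sigma/M_w$ lies in $\mathcal P$ whenever $M_w>0$. Set
\[
z_w=p^LM_w\,\eta(f(c(\nu_w)))\in\R^M,
\]
with $z_w=0$ if $M_w=0$. This is continuous in $x$, since $\eta$ is bounded. For $v\in\mathcal T$ let $z_v$ be the average of the $z_{vj}$. The map whose $v$th coordinate is
\[
\Big((M_{vj}-M_v/p)_j,\ \Psi(x_v),\ \varphi\big((z_{vj})_j\big)\Big)\in W\oplus V_1\oplus V_2
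\]
is $G$-equivariant, so it has a zero by Lemma \ref{wreath}. At this zero every leaf has mass $p^{-L}$, and thus $z_w=\eta(f(c(\nu_w)))\in P$. Going from the leaves to the root and using $\varphi$, we find that all the $z_w$ are equal. Hence the points $f(c(\nu_w))$ are within $1/\kappa$ of each other.

Let $\kappa\to\infty$ along a subsequence for which these zeros converge to a point $x$. Then $\Psi(x_v)=0$ for all $v$. Call $j$ \emph{good at $v$} if the $j$th function of $x_v$ is not repeated and its cell has solid angle less than $\delta$. At most $2m+6+1/\delta$ indices fail to be good at $v$. So the leaves all of whose letters are good make up a proportion at least $1-\varepsilon$ of all leaves.

For such a leaf $w$, let $C_w$ be the intersection of the preimages under $\pi_1,\dots,\pi_L$ of its $L$ successive cells. These cones are $\delta$-thin and have disjoint interiors. As none of the relevant functions is repeated, $\rho_w$ tends almost everywhere to the indicator of $C_w$. Therefore $\sigma(C_w)=p^{-L}$ and $\nu_w\to\sigma_{C_w}\in\mathcal P$. It follows that all the points $f(c(\sigma_{C_w}))$ coincide.\eop

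It remains to choose the centers. For a nonempty closed set $A\subset\Sp^d$ put $h_A(\theta)=\max_{a\in A}\ip a\theta$, so that $A+t=\{h_A\ge\cos t\}$ for $t\le\pi$. Under $\sigma$, the function $h_{\Sp^{d-m}}$ has a probability density $\omega(s)$ proportional to $s^{d-m}(1-s^2)^{m/2-1}$ on $(0,1)$. Write $\overline\Phi=\int_0^1\Phi\,\omega$. Let $\mathcal L$ be the set of nondecreasing $1$-Lipschitz functions on $[-1,1]$.

The following lemma is a continuous version of Gromov's estimate for the mass near the peak of a piece. We select the center from a convex set of admissible points; compare Klartag's treatment of the Euclidean case \cite{Kla}.

\begin{lemma}\label{center}
For every $\varepsilon>0$ there are a continuous map $c:\mathcal P\to\Sp^d$ and a number $\delta>0$ such that every $\delta$-thin convex cone $C$ of positive measure satisfies
\[
\int\Phi(\ip{c(\sigma_C)}\theta)\,d\sigma_C(\theta)\ge\overline\Phi-\varepsilon\qquad\text{for all }\Phi\in\mathcal L .
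\]
\end{lemma}

\pf For a probability measure $\nu$ on $\Sp^d$, let $\hat\nu$ be the measure $r^d\,dr\,d\nu(\theta)$ on $\R^{d+1}$. Let $\mathcal F$ be the set of $\nu$ such that $\hat\nu$ is log-concave and its support spans a space of dimension at most $m+1$. Both conditions pass to weak limits, so $\mathcal F$ is compact. For $\nu\in\mathcal F$, let $\Gamma(\nu)$ be the set of $x\ne0$ such that
\begin{equation}\label{gamma}
(d-m)\int\psi(z)\,\frac{|x|^2}{\ip xz_+}\,d\hat\nu(z)\le-\int\partial_x\psi\,d\hat\nu
\end{equation}
for all compactly supported $C^1$ functions $\psi\ge0$. Here $1/0=\infty$ and $0\cdot\infty=0$.

\medskip\noindent\emph{Step 1. The sets $\Gamma(\nu)$ are convex cones and have closed graph in $\mathcal F\times(\R^{d+1}\setminus\{0\})$.}
Condition \eqref{gamma} forces $\ip xz>0$ almost everywhere. On this range $|x|^2/\ip xz$ is convex and homogeneous of degree one in $x$, while the right side is linear in $x$. This gives the first assertion. The right side is continuous in $(\nu,x)$. The left side is the supremum of the continuous expressions obtained by truncating the fraction at a constant. This gives the second.

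\medskip\noindent\emph{Step 2. Each $\Gamma(\nu)$ is nonempty.}
By Borell's theorem \cite{Bor}, a log-concave Radon measure has a log-concave density on the affine hull of its support. For $\hat\nu$ this hull is a linear space of dimension $l+1\le m+1$, and the density is homogeneous of degree $d-l$. On the relative interior $K$ of the support, write the density as $u^{d-l}$. The function $u$ is positive and homogeneous of degree one, with convex superlevel sets. Hence it is concave, superadditive and bounded above by a linear function.

Let $x_0\ne0$ be the point of the closure of $\{u\ge1\}$ nearest to the origin, and put $x=x_0/|x_0|$. For $z\in K$ we have $\ip xz\ge|x_0|u(z)$, because $z/u(z)\in\{u\ge1\}$. Thus, for $\tau>0$,
\[
u(z+\tau x)\ge u(z)+\tau/|x_0|\ge u(z)\big(1+\tau/\ip xz\big).
\]
Raising this to the power $d-l\ge d-m\ge1$ and integrating gives
\[
\int\psi(z-\tau x)\,d\hat\nu(z)\ge\int\psi(z)\Big(1+\frac{(d-m)\tau}{\ip xz}\Big)\,d\hat\nu(z).
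\]
Subtract $\int\psi\,d\hat\nu$, divide by $\tau$ and let $\tau\to0$ to obtain \eqref{gamma}.

\medskip\noindent\emph{Step 3. If $x\in\Gamma(\nu)$ and $|x|=1$, then $\int\Phi(\ip x\theta)\,d\nu\ge\overline\Phi$ for all $\Phi\in\mathcal L$.}
Write $s=\ip x\theta$, which is positive $\nu$-almost everywhere. In \eqref{gamma} take $\psi(r\theta)=\alpha(r)g(s)$, where $\alpha\ge0$ is a bump function on $(0,\infty)$ and $g\ge0$ is $C^1$ on $[-1,1]$. Integrating by parts in $r$ gives
\[
\int\Lambda g(s)\,d\nu\le0,\qquad
\Lambda g=(1-s^2)g'+\Big(\frac{d-m}s-d\cdot s\Big)g=\frac{\big((1-s^2)\omega g\big)'}{\omega}.
\]
By uniform approximation we may assume that $\Phi$ is constant near $0$ and near $1$. Then
\[
g(s)=\frac1{(1-s^2)\,\omega(s)}\int_0^s(\overline\Phi-\Phi)\,\omega
\]
is nonnegative and $C^1$ on $[0,1]$, and $\Lambda g=\overline\Phi-\Phi$. For $\tau>0$, the function $g+\tau$ extends to a positive $C^1$ function on $[-1,1]$. Since $\Lambda1\ge-d$, we get $\int(\overline\Phi-\Phi)\,d\nu\le\tau d$. Now let $\tau\to0$.

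Taking $\Phi(s)=s$ shows that $\ip x{b(\nu)}\ge s_0$, where $s_0=\int_0^1s\,\omega(s)\,ds>0$. In particular $\mathcal F\subset\mathcal P$.

\medskip\noindent\emph{Step 4. The map $c$.}
Metrize weak convergence by the Kantorovich distance $\operatorname{dist}$, so that $|b(\nu)-b(\nu')|\le\operatorname{dist}(\nu,\nu')$. For unit vectors $x$, the function
\[
J(\nu,x)=\inf_{\Phi\in\mathcal L}\Big(\int\Phi(\ip x\theta)\,d\nu-\overline\Phi\Big)
\]
is $1$-Lipschitz in each variable. For $0<\tau<s_0/2$, choose a finite $\tau$-net $\{\nu_i\}$ of $\mathcal F$ and unit vectors $x_i\in\Gamma(\nu_i)$. Let $c_\tau(\nu)$ be the unit vector in the direction of
\[
\operatorname{dist}(\nu,\mathcal F)\,b(\nu)+\sum_i\big(2\tau-\operatorname{dist}(\nu,\nu_i)\big)_+\,x_i .
\]
For $\nu\in\mathcal P$ some term is nonzero, and every nonzero term has positive inner product with $b(\nu)$. So $c_\tau$ is well defined and continuous on $\mathcal P$.

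Suppose that $\tau\to0$ and $\nu^\tau\to\nu$ in $\mathcal F$ along a sequence. By Carath\'eodory's theorem, $c_\tau(\nu^\tau)$ is a positive multiple of a convex combination of at most $d+2$ vectors $x_i$ with $\operatorname{dist}(\nu^\tau,\nu_i)<2\tau$. By Step 1, every limit point $x$ of $c_\tau(\nu^\tau)$ lies in $\Gamma(\nu)$, and then $J(\nu,x)\ge0$ by Step 3. By compactness, for small $\tau$ the map $c=c_\tau$ satisfies $J(\nu,c(\nu))>-\varepsilon$ on $\mathcal F$, and hence on an open neighborhood of $\mathcal F$.

It remains to see that $\sigma_C$ lies in this neighborhood when $C$ is thin enough. Let $C_j$ be $\delta_j$-thin with $\delta_j\to0$ and $\sigma_{C_j}\to\nu$. Then $\hat\nu$ is log-concave, being a limit of multiples of Lebesgue measure on convex cones. If its support contained $m+2$ independent vectors, some $\pi_i$ would map them to a basis. The cones $C_j$ would contain vectors converging to them, so the solid angles of $\pi_i(C_j)$ would stay bounded below. Thus $\nu\in\mathcal F$.\eop

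\noindent\textbf{Proof of Theorem 2.}
Given $0<\varepsilon<1$, take $c$ and $\delta$ from Lemma \ref{center}, and then a point $y_\varepsilon$ and a family of cones from Lemma \ref{partition}. The fiber $A_\varepsilon=f^{-1}(y_\varepsilon)$ contains every center $c(\sigma_C)$, so $h_{A_\varepsilon}(\theta)\ge\ip{c(\sigma_C)}\theta$. Summing over the cones, every nonnegative $\Phi\in\mathcal L$ satisfies
\[
\int\Phi(h_{A_\varepsilon})\,d\sigma\ge(1-\varepsilon)(\overline\Phi-\varepsilon).
\]
Let $\varepsilon\to0$ along a sequence for which $y_\varepsilon$ converges to a point $y$ of the compact set $f(\Sp^d)$, and put $A=f^{-1}(y)$. Then $\limsup h_{A_\varepsilon}\le h_A$, so Fatou's lemma gives $\int\Phi(h_A)\,d\sigma\ge\overline\Phi$. By scaling, this holds for every nonnegative nondecreasing Lipschitz function $\Phi$. Letting $\Phi$ decrease to the indicator of $[\cos t,1]$ gives $\sigma(A+t)\ge\sigma(\Sp^{d-m}+t)$.\eop

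Two consequences follow. For the first, note that a $1$-Lipschitz map sends $f^{-1}(y)+t$ into the closed ball $B(y,t)$. For the second, map the sphere to the nerve of the cover; each fiber lies in one member of the cover.

\stm{Corollary 1.}{Let $1\le m<d$. For every $1$-Lipschitz map $f$ from $\Sp^d$ to a metric space of covering dimension at most $m$, there is a point $y$ with $\sigma(f^{-1}(B(y,t)))\ge\sigma(\Sp^{d-m}+t)$ for all $t>0$. Every finite open cover of $\Sp^d$ of multiplicity at most $m+1$ has a member $O$ with $\sigma(O+t)\ge\sigma(\Sp^{d-m}+t)$ for all $t>0$.}

\section{Remarks on the proofs}

The bound $d\le4$ enters only in the case analysis for Theorem 1. In any dimension, Lemma \ref{division}(1) shows that a balanced set splits as soon as $n$ is divisible by a prime power greater than $d$. So, for fixed $d$ and $k$, a smallest balanced set without the desired partition must have $n$ dividing $\operatorname{lcm}(1,\dots,d)$. We do not decide these remaining values of $n$ for $d\ge5$.

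In Lemma \ref{partition}, repeated functions are what makes the dimensions match. Forcing all $p$ functions to differ through Claim \ref{tests}(b) would need $\dim V_1\ge p-2$, and at most $p-m-4$ dimensions are available. The shortfall does not depend on $p$, so the cells we discard have negligible measure when $p$ is large. Finally, the identity map of $\Sp^d$ shows that the assumption $m<d$ in Theorem 2 cannot be dropped.

\end{document}
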